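\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\def\<{\langle}
\def\>{\rangle}
\def\R{\mathbb R}
\def\Sn{\mathbb S^n}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}

\begin{document}
\title[Quermassintegral inequalities]{Quermassintegral inequalities for $k$-convex domains without starshapedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp inequality between surface area and total $\sigma_m$-curvature for all $(m+1)$-convex domains, by transporting the boundary to the unit sphere. In particular, Minkowski's inequality holds for $2$-convex domains in every dimension. We also prove the quermassintegral inequalities for all $k$-convex domains, up to a dimensional constant.
\end{abstract}

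\maketitle

The Alexandrov--Fenchel inequalities \cite{Sch} compare the quermassintegrals of a convex body with one another. Throughout this paper, $\Omega\subset\R^{n+1}$, $n\ge2$, is a nonempty bounded open set with smooth boundary $M$. We write $X$ for the position vector, $\nu$ for the outer normal, $d\mu$ for the area element, $h$ for the second fundamental form and $\kappa_1\ge\cdots\ge\kappa_n$ for the principal curvatures. Let $\sigma_m$ be the $m$th elementary symmetric function, $H=\sigma_1(h)$ and $\omega=|\Sn|$. Up to constant factors, $V_{n+1}(\Omega)$ is the volume of $\Omega$ and
\[
V_{n-m}(\Omega)=\int_M\sigma_m(h)\,d\mu .
\]
With $\mathbb B$ the unit ball, a convex $\Omega$ satisfies
\begin{equation}\label{AFI}
\Big(\frac{V_{n+1-m}(\Omega)}{V_{n+1-m}(\mathbb B)}\Big)^{\frac1{n+1-m}}\le
\Big(\frac{V_{n-m}(\Omega)}{V_{n-m}(\mathbb B)}\Big)^{\frac1{n-m}},\qquad 0\le m\le n-1 .
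\end{equation}
The case $m=1$ is Minkowski's inequality. The natural non-convex setting for (\ref{AFI}) is the following.

\begin{defi}
Let $\bar\Gamma_k$ be the closed G\aa rding cone, defined by $\sigma_1,\dots,\sigma_k\ge0$. We call $\Omega$ $k$-convex if $h\in\bar\Gamma_k$ at every point of $M$.
\end{defi}

Guan and Li \cite{GL} proved (\ref{AFI}) for $m\le k$ when $\Omega$ is $k$-convex and starshaped, and left the non-starshaped case open. Our main result needs no assumption on the shape or topology of $\Omega$.

\begin{theo}\label{tA}
Suppose $\Omega$ is $k$-convex, $2\le k\le n$. Then for $1\le m\le k-1$,
\begin{equation}\label{main}
\int_M\sigma_m(h)\,d\mu\ \ge\ \binom nm\,\omega^{\frac mn}\,|M|^{\frac{n-m}n}.
\end{equation}
Equality holds only for balls. In particular, (\ref{AFI}) with $m=1$ is true for every $2$-convex domain.
\end{theo}

Inequality (\ref{main}) is what one obtains by composing the cases $1,\dots,m$ of (\ref{AFI}). A $2$-convex domain satisfies $|\kappa_i|\le H$. In high dimensions, much less is needed for Minkowski's inequality. Define $\theta_n>0$ and $\beta_n$ by
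\[
\theta_n(1+\theta_n)^{n-1}=2,\qquad \beta_n=\frac{1-\theta_n}{2\theta_n}.
\]
Then $\beta_n>1$ for $n\ge8$, and $\beta_n\sim n/(2\log n)$ as $n\to\infty$.

\begin{theo}\label{tB}
Let $n\ge8$. With no curvature assumption on $\Omega$,
\[
\int_M\max\Big\{|H|,\frac{|\kappa_1|}{\beta_n},\frac{|\kappa_n|}{\beta_n}\Big\}\,d\mu\ \ge\ n\,\omega^{\frac1n}|M|^{\frac{n-1}n},
\]
with equality only for balls. In particular, (\ref{AFI}) with $m=1$ is true whenever $|\kappa_i|\le\beta_nH$ for all $i$.
\end{theo}

If the sharp constant is given up, the whole range of \cite{GL} can be reached.

\begin{theo}\label{tC}
Suppose $\Omega$ is $k$-convex. Then (\ref{AFI}) holds for all $m\le\min(k,n-1)$, once its right side is multiplied by a constant depending only on $n$.
\end{theo}

The problem goes back to Trudinger \cite{Tru}, whose argument is incomplete (see \cite{GL}). The case $m=1$ of (\ref{AFI}) is known for outward minimising domains, by work of Huisken; see \cite{GL,FS,AFM}. Spiral-starshaped and axisymmetric domains are treated in \cite{Li} and \cite{SW}. In $\R^3$, Minkowski's inequality was recently proved for all mean convex domains by Li--Li \cite{LL1,LL2} and Fogagnolo--Mazzieri \cite{FM}. The paper \cite{LL1} also proves the case $m=n-1$ for strictly $(n-1)$-convex spheres.

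The closest earlier work is that of Chang--Wang \cite{CW1,CW2} and Qiu \cite{Qiu}, who also use optimal transport on $(m+1)$-convex domains. They obtained (\ref{AFI}) with a non-sharp constant, and the sharp lower bound for $\int_M\sigma_m$ in terms of the \emph{volume}. Theorem \ref{tA} and the isoperimetric inequality imply the latter. Theorem \ref{tC} removes the extra order of convexity from the former; its case $m=1$ is contained in the Michael--Simon inequality \cite{MS}.

The use of transport on submanifolds comes from Castillon \cite{Cas} and Brendle--Eichmair \cite{BE}. Our Jacobian computation is the one underlying \cite{Br,BE}, where the constant is that of a flat disc. Two further ingredients give the constant of the sphere. The first is an integral identity which absorbs the tilt between the transport direction and $\nu$. The second is a way of handling points whose mass is sent to both sides of $M$.

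\medskip

We begin with the identity. Fix $1\le m\le n-1$ and put $C_m=\binom nm$. For a function $w$ on $M$ with $|\nabla w|<1$, let
\[
t=\sqrt{1-|\nabla w|^2},\qquad t_a=\sqrt{1-a^2|\nabla w|^2},\qquad e=\frac{\nabla w}{|\nabla w|}.
\]
Where $\nabla w=0$, $e$ is any unit tangent vector. A prime denotes the restriction of a symmetric form to $e^\perp\subset T_xM$. With $A=\nabla^2w+th$, define
\[
\rho(w)=\frac{\sigma_m(A)-(1-t^2)\sigma_m(A')}t
+(m+1)(1-t^2)\int_0^1\sigma_m\big((a\nabla^2w+t_ah)'\big)\frac{a\,da}{t_a}.
\]
This is a continuous function of $(x,\nabla w,\nabla^2w)$.

\begin{prop}\label{pId}
If $w$ is smooth and $|\nabla w|<1$, then $\int_M\rho(w)\,d\mu=\int_M\sigma_m(h)\,d\mu$.
\end{prop}

\begin{proof}
Let $Y_a:M\to\R^{n+1}$ be a piecewise smooth path of maps from $0$ to $\nu$, and let $s\in\R$. By Stokes' theorem, the signed volume
\[
\iint\det\big(s\,\partial_aY_a,\ dX+s\,dY_a\big)\,da\,d\mu
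\]
does not depend on the path. For $Y_a=a\nu$, the coefficient of $s^{m+1}$ is $\frac1{m+1}\int_M\sigma_m(h)$. Now put $\xi_a=a\nabla w+t_a\nu$ and $\xi=\xi_1$. Go first from $0$ to $\xi$ along $a\xi$, and then from $\xi$ to $\nu$ along $\xi_a$ with $a$ decreasing.

The orthogonal projection $\Pi:T_xM\to\xi^\perp$ fixes $e^\perp$, and $|\Pi e|=t$. Since $d\xi\perp\xi$, we may write $d\xi=S\Pi$, and then $S(\Pi v,\Pi v)=A(v,v)$. So the matrix of $S$ is that of $A$ with the row and column of $e$ divided by $t$, and
\begin{equation}\label{SA}
t\sigma_m(S)=\frac{\sigma_m(A)-(1-t^2)\sigma_m(A')}t .
\end{equation}
On the first leg the determinant is $st\det(I+saS)$.

On the second leg, $\partial_a\xi_a$ vanishes where $\nabla w=0$. Elsewhere $\partial_a\xi_a$ and $\xi_a$ are orthogonal and span the plane of $e$ and $\nu$. As $d\xi_a\perp\xi_a$, the determinant factors as
\[
s\<\partial_a\xi_a,\nu\>\det\big(I+s(a\nabla^2w+t_ah)'\big),\qquad
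\<\partial_a\xi_a,\nu\>=-\frac{a(1-t^2)}{t_a}.
\]
Comparing the coefficients of $s^{m+1}$ gives the claim.
\end{proof}

We will use the following standard facts. If $A$ has eigenvalues $\lambda$ and $v$ is a unit vector, then in an eigenbasis
\begin{equation}\label{restr}
\sigma_j(A|_{v^\perp})=\sum_iv_i^2\,\sigma_j(\lambda|i),
\end{equation}
where $(\lambda|i)$ omits $\lambda_i$. The restriction of a form in $\bar\Gamma_l$ to a hyperplane lies in $\bar\Gamma_{l-1}$. If $A\in\bar\Gamma_2$, then $|A(v,v)|\le\tr A$. If $A\ge0$, then MacLaurin's inequality gives $\sigma_m(A)\ge C_m(\det A)^{m/n}$.

\begin{lemm}\label{lAlg}
{\rm(i)} Let $S\ge0$ be a form in $n$ variables, $v_i$ unit vectors, $a>0$, $b_i\ge0$ and $s=a+\sum b_i$. Then
\[
a\,\sigma_m(S)+\sum b_i\,\sigma_m(S|_{v_i^\perp})\ge C_m\,s^{1-\frac mn}(a\det S)^{\frac mn}.
\]

{\rm(ii)} Let $B\ge0$ and $h\in\bar\Gamma_{m+1}$. Write $\sigma_m(B+yh)=\sum q_jy^j$ and $\sigma_m(B'+yh')=\sum q_j'y^j$. Then $q_j\ge0$, $q_j'\ge0$ and $q_1'\le2q_1$. If $Be=0$, then $q_1\ge|h(e,e)|\,\sigma_{m-1}(B')$.
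\end{lemm}

\begin{proof}
(i) By (\ref{restr}), the sum equals $(s-a)\sigma_m(S|_{v^\perp})$ for a single unit vector $v$. Multiply the row and column of $v$ in $S$ by $\sqrt{a/s}$, and call the result $\tilde S$. The left side is $s\,\sigma_m(\tilde S)$, and $\det\tilde S=a\det S/s$. Apply MacLaurin's inequality.

(ii) Write $B=\sum b_iv_i\otimes v_i$ with $v_i$ orthonormal, and let $V_I$ be the span of $\{v_i\}_{i\in I}$. Expanding principal minors gives
\[
q_j=\sum_{|I|=m-j}\Big(\prod_{i\in I}b_i\Big)\,\sigma_j(h|_{V_I^\perp}),\qquad h|_{V_I^\perp}\in\bar\Gamma_{j+1}.
\]
Hence $q_j\ge0$. Likewise $q_j'\ge0$, since $h'\in\bar\Gamma_m$. If $Be=0$, take $e$ among the $v_i$. Then $\tr h|_{V_I^\perp}\ge|h(e,e)|$ in each nonzero term of $q_1$, which proves the last assertion.

Both $q_1$ and $q_1'$ are homogeneous of degree $m-1$ in the $b_i$ and affine in each of them. To prove $q_1'\le2q_1$ we may therefore assume that $B$ has rank $m-1$, with range $V$. If $e\in V$, then $q_1'=0$. Otherwise
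\[
q_1=\sigma_{m-1}(B)\tr h|_{V^\perp},\qquad q_1'=\sigma_{m-1}(B')\tr h|_{(V+\R e)^\perp}.
\]
Here $\sigma_{m-1}(B')\le\sigma_{m-1}(B)$. The second trace is at most twice the first, because $h|_{V^\perp}\in\bar\Gamma_2$.
\end{proof}

Call $w$ \emph{admissible} at a point if $|\nabla w|<1$ and $B=\nabla^2w+\tau h\ge0$ there for some $\tau$ with $|\tau|\le t$. It is important that $\tau$ may be negative. Put
\[
\chi(t)=t+(m+1)(1-t^2)\int_0^1\frac{a^{m+1}}{t_a}\,da,\qquad t_a^2=1-a^2(1-t^2).
\]
This function is continuous on $[0,1]$, and $\chi(1)=1$. For $t<1$, the increasing functions $(m+1)a^m$ and $(1-t^2)a/t_a$ of $a$ have integrals $1$ and $1-t$. So $\chi(t)>1$ by Chebyshev's integral inequality.

\begin{lemm}\label{lPt}
If $h\in\bar\Gamma_{m+1}$ and $w$ is admissible, then
\[
\rho(w)\ge\frac{\sigma_m(B)-\sigma_m(B')}t+\chi(t)\,\sigma_m(B')\ge0 .
\]
If $\tau=0$, the term $q_1$ of Lemma \ref{lAlg} may be added to the middle expression.
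\end{lemm}

\begin{proof}
Let $\delta=t-\tau\in[0,2t]$ and $b=t_a-at+a\delta$. Then $A=B+\delta h$ and $a\nabla^2w+t_ah=aB+bh$. Thus $\rho(w)=\sum_j\rho_j$, where
\[
\rho_j=\frac{\delta^j}t\big(q_j-(1-t^2)q_j'\big)+(m+1)(1-t^2)\,q_j'\int_0^1\frac{a^{m-j+1}b^j}{t_a}\,da .
\]
The middle expression is $\rho_0$, and it is nonnegative because $B\ge0$. Since $t_a\ge t$, we have
\[
b\ge a\delta,\qquad b\ge\frac{\delta t_a}{2t},\qquad b\ge\delta\sqrt{\frac{at_a}t}.
\]
Indeed, each inequality is affine in $\delta$, and holds at $\delta=0$ and at $\delta=2t$, where $b=t_a+at$. The second one gives $\rho_1\ge\frac\delta t(q_1-\frac12q_1')\ge0$. For $j\ge2$, the first and third give $b^j\ge a^{j-1}\delta^jt_a/t$, so that $\rho_j\ge\delta^jq_j/t\ge0$. If $\tau=0$, then $\delta=t$, $b=t_a$ and $\rho_1=q_1$.
\end{proof}

\medskip

We now choose the function to which Proposition \ref{pId} will be applied. Rescale so that $|M|=\omega$. By Kantorovich duality \cite[Theorem 5.10]{Vil}, there are $f\in C(\Sn)$ and a measure $\gamma$ on $M\times\Sn$, with marginals $d\mu$ and the spherical measure $d\xi$, such that $\gamma$ is concentrated on
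\[
Z=\{(x,\xi)\in M\times\Sn: u(x)=\<x,\xi\>-f(\xi)\},\quad\text{where}\quad u(x)=\max_{\xi\in\Sn}\big(\<x,\xi\>-f(\xi)\big).
\]
If $(x,\xi)\in Z$, we call $\xi$ a \emph{direction} of $x$. Every point of $M$ has one. The function $u$ is defined and $1$-Lipschitz on $\R^{n+1}$, and
\begin{equation}\label{supp}
u(y)\ge u(x)+\<\xi,y-x\>\qquad\text{for }(x,\xi)\in Z,\ y\in\R^{n+1}.
\end{equation}

The restriction $u|_M$ is semiconvex. By Alexandrov's theorem \cite[Theorem 14.25]{Vil}, there is a Borel set $G\subset M$ of full measure at whose points $u|_M$ has a second order expansion and $\nabla u$ is differentiable relative to the set where it exists. From now on $t$ and $e$ refer to $u$, and $t=0$ is allowed. If $x\in G$ has direction $\xi$, then $u-\<\xi,X\>$ is minimal at $x$. Hence
\[
\xi=\nabla u+\tau\nu,\qquad\tau=\pm t,\qquad B=\nabla^2u+\tau h\ge0 .
\]
So the part of $Z$ over $G$ consists of three graphs, with $\tau>0$, $\tau<0$ and $\tau=0$. Let $J$ be the Jacobian of $x\mapsto\xi$ on each of them.

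If $t>0$, define $S$ on $\xi^\perp$ by $S(\Pi v,\Pi v)=B(v,v)$, as in Proposition \ref{pId}. Then $B'$ is the restriction of $S$ to a hyperplane, and
\[
J=t\det S=t^{-1}\det B .
\]
If $t=0$, then $\xi=e$, and $Be=0$ because $|\nabla u|$ is maximal. From $d\xi(v)=Bv-h(v,e)\nu$ we get
\[
J=|h(e,e)|\det B' .
\]

Each of the three maps is differentiable relative to its domain, hence Lipschitz on countably many pieces. The area formula \cite[3.2.5]{Fed} therefore gives, for Borel $\varphi\ge0$,
\begin{equation}\label{area}
\int_G\sum_{\xi:(x,\xi)\in Z}\varphi J\,d\mu=\int_{\Sn}\sum_{x\in G:(x,\xi)\in Z}\varphi\,d\xi .
\end{equation}
In particular, the directions occurring with $J=0$ form a null set. Let $\alpha(x,\xi)$ be the fraction of the mass at $x$ that $\gamma$ sends to $\xi$, chosen so that $\sum_\xi\alpha=1$ for every $x\in G$. Since the second marginal of $\gamma$ is $d\xi$, (\ref{area}) yields
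\begin{equation}\label{mass}
\sum_{x\in G:(x,\xi)\in Z}\frac{\alpha(x,\xi)}{J(x,\xi)}=1\qquad\text{for almost every }\xi .
\end{equation}

Call $x\in G$ \emph{split} if it has two directions $\xi^\pm=\nabla u\pm t\nu$, both with $\alpha>0$. We then write $\alpha^\pm,B^\pm,S^\pm,J^\pm$ for the corresponding quantities. At a split point, $J^+$ and $J^-$ may both be less than $1$. The next lemma, which uses that $M$ bounds a domain, finds another point to make up the loss.

\begin{lemm}\label{lRay}
There is a null set $N\subset\Sn$, containing the directions that occur with $J=0$ and those for which (\ref{mass}) fails, with the following property. To each split point $x$ with $\xi^-\notin N$ one can assign, injectively, a point $y\in G$ whose only direction is $\xi^-$, such that
\[
t(y)>0,\qquad S(y)\le S^-,\qquad\frac{\alpha^-}{J^-}+\frac1{J(y)}\le1 .
\]
\end{lemm}

\begin{proof}
Let $(x,\xi)\in Z$. By (\ref{supp}) and the Lipschitz bound, $u(x+\ell\xi)=u(x)+\ell$ for $\ell\ge0$. So if $y=x+\ell\xi\in M$ with $\ell>0$, then $\xi$ is a direction of $y$. It is the only one, since (\ref{supp}) gives $u(x)\ge u(y)-\ell\<\eta,\xi\>$ for any direction $\eta$ of $y$.

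Take two such pairs $(y_i,\xi_i)$ with $\ell_i\ge\ell_0>0$. Apply (\ref{supp}) for $(y_2,\xi_2)$ at the point $y_1-\ell_0\xi_1$, exchange the indices, and add. This gives
\[
\ell_0|\xi_1-\xi_2|^2\le\<\xi_1-\xi_2,y_1-y_2\> .
\]
Thus $\xi$ is a Lipschitz function of $y$ on $\{\ell\ge\ell_0\}$, and the directions for which some such $y$ lies in $M\setminus G$ form a null set. We include them in $N$.

Now let $x$ be split and $\xi=\xi^-\notin N$. The ray from $x$ in the direction $\xi$ enters $\Omega$. Let $y$ be the far end of the maximal initial segment of this ray contained in $\bar\Omega$. Then $y\in G$. If the ray were tangent to $M$ at $y$, we would have $h(\xi,\xi)=0$ there, because the ray lies in $\bar\Omega$ just before $y$ and leaves $\bar\Omega$ at points arbitrarily close to $y$. This would give $J(y)=0$, which is excluded. So $t(y)>0$.

The last inequality of the lemma follows from (\ref{mass}). Two split points with the same $y$ would lie on one ray, and the later one would have only one direction. So the assignment is injective.

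Finally, let $v\in\xi^\perp$. Take curves $x(s),y(s)$ in $M$ through $x,y$ whose initial velocities both project to $v$. Then
\[
u(y(s))-u(x(s))\le|y(s)-x(s)|=\<\xi,y(s)-x(s)\>+O(s^4).
\]
The terms of order $s^2$ give $S(y)(v,v)\le S^-(v,v)$.
\end{proof}

Since $\gamma(M\times N)=0$, for almost every $x$ all directions with $\alpha>0$ lie outside $N$. By (\ref{mass}), these directions satisfy
\begin{equation}\label{Jalpha}
J\ge\alpha .
\end{equation}
The lack of smoothness of $u$ is handled as follows.

\begin{lemm}\label{lFatou}
Let $F(w)$ be a continuous function of $(x,\nabla w,\nabla^2w)$ on $\{|\nabla w|<1\}$ which is nonnegative wherever $w$ is admissible. Suppose $\int_MF(w)\,d\mu=I$ for all smooth $w$ with $|\nabla w|<1$. Then
\[
\int_G\liminf_{r\uparrow1}F(ru)\,d\mu\le I .
\]
\end{lemm}

\begin{proof}
Let $\pi$ be the nearest point projection to $M$ and $\eta_\varepsilon$ a standard mollifier on $\R^{n+1}$. Put $u_\varepsilon=(u\circ\pi)*\eta_\varepsilon$. At $x\in G$ the function $u\circ\pi$ has a second order expansion, so the $2$-jet of $u_\varepsilon|_M$ at $x$ converges to that of $u$.

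Fix $x_0\in M$ and choose, measurably in $v$, a direction $\xi_v$ of $\pi(x_0-v)$. By (\ref{supp}),
\[
u_\varepsilon(x)\ge u_\varepsilon(x_0)+\int\<\xi_v,\pi(x-v)-\pi(x_0-v)\>\,\eta_\varepsilon(v)\,dv,
\]
with equality at $x_0$. For $|v|\le\varepsilon$, the map $\pi(\cdot-v)|_M$ is within $O(\varepsilon)$ of $X$ in $C^2$. Let $\zeta=\int\xi_v\eta_\varepsilon\,dv$, so that $|\zeta|\le1$. It follows that at $x_0$
\[
\nabla u_\varepsilon=\zeta^\top+O(\varepsilon),\qquad\nabla^2u_\varepsilon+\<\zeta,\nu\>h\ge-C\varepsilon,
\]
uniformly in $x_0$. For fixed $r\in(0,1)$ and small $\varepsilon$, the function $ru_\varepsilon+C\varepsilon|X|^2/2$ is therefore admissible everywhere, with $\tau=\<r\zeta+C\varepsilon X,\nu\>$. Apply Fatou's lemma as $\varepsilon\to0$, and again as $r\uparrow1$.
\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{tA}.}
We have $h\in\bar\Gamma_{m+1}$ and $|M|=\omega$, and must show that $\int_M\sigma_m(h)\ge C_m|M|$. For $x\in G$ with direction $\xi$, put
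\[
R(x,\xi)=\begin{cases}t\sigma_m(S)+(1-t)\sigma_m(B'),&t>0,\\
\sigma_m(B')+|h(e,e)|\,\sigma_{m-1}(B'),&t=0.\end{cases}
\]
Then $R(x,\xi)\ge C_mJ^{m/n}$. For $t>0$ this is Lemma \ref{lAlg}(i), and for $t=0$ it is MacLaurin's inequality for $B'\oplus|h(e,e)|$. Moreover
\[
\liminf_{r\uparrow1}\rho(ru)\ge R(x,\xi)+(\chi(t)-1)\,\sigma_m(B').
\]
For $t>0$ this follows from Lemma \ref{lPt} and (\ref{SA}), with $B$ in place of $A$. For $t=0$ apply Lemma \ref{lPt} to $ru$ with $\tau=0$, and use the last part of Lemma \ref{lAlg}(ii).

Let $R(x)$ be the maximum of $R(x,\xi)$, and $D(x)$ the minimum of $\sigma_m(B')$, over the directions with $\alpha>0$. By (\ref{Jalpha}), $D>0$ almost everywhere. Proposition \ref{pId} and Lemma \ref{lFatou} give
\begin{equation}\label{red}
\int_M\sigma_m(h)\,d\mu\ge\int_GR\,d\mu+\int_G(\chi(t)-1)D\,d\mu .
\end{equation}
We claim that $\int_G(R-C_m)\,d\mu\ge0$. To see this, we define a function $\varphi(x,\xi)$ such that $R(x)-C_m\ge\sum_\xi\varphi$ almost everywhere.

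\smallskip
\noindent{\it Case 1. $x$ is not split.}
Put $\varphi=\alpha\,(R(x)-C_m)$. If $\xi\notin N$ and $\alpha>0$, then $J\ge\alpha=1$, and so $\varphi\ge0$.

\smallskip
\noindent{\it Case 2. $x$ is split.}
Put $\varphi(x,\xi^+)=0$ and
\[
\varphi(x,\xi^-)=\lambda\,\big(\sigma_m((B^-)')-C_m\big),\qquad\lambda=\min(\alpha^-,1-t).
\]
We check that $R(x)-C_m\ge\varphi(x,\xi^-)$ when $\xi^\pm\notin N$. Suppose first that $\alpha^+>t$, so that $\lambda=\alpha^-$. Lemma \ref{lAlg}(i) and (\ref{Jalpha}) give
\[
t\sigma_m(S^+)+(\alpha^+-t)\,\sigma_m((B^+)')\ge C_m(\alpha^+)^{1-\frac mn}(J^+)^{\frac mn}\ge C_m\alpha^+ .
\]
Since $B^+=B^-+2th$, Lemma \ref{lAlg}(ii) gives $\sigma_m((B^+)')\ge\sigma_m((B^-)')$. Hence
\[
R(x,\xi^+)\ge C_m\alpha^++\alpha^-\sigma_m((B^-)'),
\]
as required. Suppose next that $\alpha^+\le t$, so that $\lambda=1-t$. With $y$ as in Lemma \ref{lRay}, we have $\det S^-\ge\det S(y)\ge J(y)\ge1$. Hence $\sigma_m(S^-)\ge C_m$, and
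\[
R(x,\xi^-)\ge C_mt+(1-t)\,\sigma_m((B^-)'),
\]
as required.

\smallskip
In both cases $\varphi\ge-C_m\alpha$, and $\varphi=0$ where $\alpha=0$. So (\ref{area}) applies, and
\[
\int_G(R-C_m)\,d\mu\ge\int_{\Sn}\sum_x\frac\varphi J\,d\xi .
\]
Fix $\xi\notin N$. A negative term in the sum can come only from a split point $x$ with $\xi^-=\xi$. Pair it with the term of the point $y$ from Lemma \ref{lRay}, which is not split. Let
\[
a=\frac{t(y)}{J(y)}=\frac1{\det S(y)},\qquad b_1=\frac{1-t(y)}{J(y)},\qquad b_2=\frac\lambda{J^-}.
\]
By Lemma \ref{lRay}, $s=a+b_1+b_2\le1$. The two terms add up to
\[
a\,\sigma_m(S(y))+b_1\sigma_m(B(y)')+b_2\sigma_m((B^-)')-C_ms .
\]
Since $S^-\ge S(y)$, the form $(B^-)'$ dominates the restriction of $S(y)$ to a hyperplane. By Lemma \ref{lAlg}(i), the last display is at least $C_m(s^{1-m/n}-s)\ge0$. This proves the claim, and (\ref{main}) follows from (\ref{red}).

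Suppose equality holds. Then the last integral in (\ref{red}) vanishes, so $t=1$ almost everywhere and $u|_M$ is locally constant. The directions are $\pm\nu$, with $B=\pm h$. Since $H\ge0$, only the sign $+$ can have $J>0$. By (\ref{Jalpha}), $h>0$ and $\det h\ge1$ almost everywhere. Equality in MacLaurin's inequality now forces $h=I$. As $|M|=\omega$, $M$ is a single unit sphere. \qed

\medskip

\noindent{\bf Proof of Theorem \ref{tB}.}
Again let $|M|=\omega$. Write $\theta=\theta_n$ and $\beta=\beta_n$, and let $\Lambda$ be the integrand in the theorem. Set $g=1+\theta(1-t)$ and
\[
F(w)=\Lambda+\dv(g\nabla w)=\Lambda+g\Delta w+\frac{\theta(1-t^2)}t\,\nabla^2w(e,e).
\]
Then $\int_MF(w)=\int_M\Lambda$ for smooth $w$. Suppose $w$ is admissible, and substitute $\nabla^2w=B-\tau h$. Because $\theta(1+2\beta)=1$, the terms containing $h$ have absolute value at most
\[
\big(tg+\beta\theta(1-t^2)\big)\Lambda=\Big(t+(1-t)\,\theta\big(t+\beta(1+t)\big)\Big)\Lambda\le\Lambda .
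\]
Using $\det B\le B(e,e)\det B'$ and the inequality of arithmetic and geometric means, we get
\[
F(w)\ge g\tr B'+\Big(g+\frac{\theta(1-t^2)}t\Big)B(e,e)\ge n\Big(\Phi(t)\frac{\det B}t\Big)^{\frac1n},
\]
where $\Phi(t)=g^{n-1}\big(t+\theta(1-t)(1+2t)\big)$. The function $\log\big((1+t)\Phi(t)\big)$ is strictly concave on $[0,1]$, and equals $\log2$ at both ends. So $\Phi(t)\ge2/(1+t)$, strictly for $0<t<1$.

Almost every $x$ has a direction with $J\ge(1+t)/2$. If $x$ is not split, this follows from (\ref{Jalpha}). If $x$ is split, Lemma \ref{lRay} gives
\[
\frac1{J(y)}\ge\frac1{\det S(y)}\ge\frac1{\det S^-}=\frac t{J^-},
\]
and hence $J^-\ge\alpha^-+t$. Together with $J^+\ge\alpha^+$, this gives $J^++J^-\ge1+t$.

Consequently $F(u)\ge n$ almost everywhere on $\{t>0\}$, strictly where $t<1$. Almost everywhere on $\{t=0\}$ we have $Be=0$, $J\ge1$ and $\Lambda\ge|h(e,e)|/\beta$, so
\[
\lim_{r\uparrow1}F(ru)=\Lambda+(1+\theta)\tr B'\ge n\Big(\frac{(1+\theta)^{n-1}}\beta J\Big)^{\frac1n}>n .
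\]
Lemma \ref{lFatou} now gives $\int_M\Lambda\ge n|M|$.

If equality holds, then $t=1$ and $u|_M$ is locally constant. Thus $B=\pm h$, and $n=\Lambda\ge\tr B\ge nJ^{1/n}\ge n$ almost everywhere. So $B=I$, and $M$ is a unit sphere. \qed

\medskip

For Theorem \ref{tC} we project to subspaces. Projections were used for related inequalities in \cite{Cas,CW1,DP}. We need two known results.

\begin{theo}[Serre \cite{Se}]\label{tSe}
Let $A$ be a smooth, compactly supported field of nonnegative symmetric matrices on $\R^p$, $p\ge2$. Then
\[
\int(\det A)^{\frac1{p-1}}\le C(p)\Big(\int|\dv A|\Big)^{\frac p{p-1}} .
\]
\end{theo}

\begin{theo}[Lin--Trudinger \cite{LT}]\label{tLT}
If $\kappa\in\bar\Gamma_m$ and $\kappa_1\ge\cdots\ge\kappa_n$, then $\sigma_{m-1}(\kappa|i)\ge c\,\sigma_{m-1}(\kappa)$ for all $i\ge m$, with $c=c(n,m)>0$.
\end{theo}

\noindent{\bf Proof of Theorem \ref{tC}.}
The case $m=0$ is the isoperimetric inequality. Let $m\ge1$ and $p=n+1-m\ge2$. We write $\sigma_j$ for $\sigma_j(h)$, and $c,C$ for positive constants depending only on $n$. Let $T=\partial\sigma_m/\partial h$ be the Newton tensor, extended by $T\nu=0$. It is nonnegative and divergence free on $M$, and $\tr(Th)=m\sigma_m$. So for every smooth vector field $Y$ on $\R^{n+1}$,
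\begin{equation}\label{fv}
\int_M\tr(T\,DY)\,d\mu=m\int_M\sigma_m\<Y,\nu\>\,d\mu .
\end{equation}

Let $E$ be a $p$-dimensional subspace, $P$ the orthogonal projection onto $E$, and $T_E$ the restriction of the form $T$ to $E$. With a mollifier $\eta_\varepsilon$ on $E$, put
\[
A(z)=\int_M\eta_\varepsilon(z-PX)\,T_E\,d\mu .
\]
By (\ref{fv}), $\int_E|\dv A|\le m\int_M\sigma_m$. The concavity and homogeneity of $\det^{1/p}$ give $\int_M(\det T_E)^{1/p}\le\int_E(\det A)^{1/p}$. Apply H\"older's inequality on the support of $A$, then Theorem \ref{tSe}, and let $\varepsilon\to0$. We obtain
\begin{equation}\label{proj}
\int_M(\det T_E)^{\frac1p}\,d\mu\le C\,|PM|^{\frac1p}\int_M\sigma_m\,d\mu .
\end{equation}
By Theorem \ref{tLT}, $T$ has $p$ eigenvalues that are at least $c\,\sigma_{m-1}$. So the average over $E$ of the left side of (\ref{proj}) is at least $c\int_M\sigma_{m-1}$.

It remains to bound the average of $|PM|$. Let $\nu^\perp=\nu-P\nu$. The coarea factor of $P|_M$ is $|\nu^\perp|$. For almost every $z\in PM$, the slice $M\cap(z+E^\perp)$ is a nonempty closed hypersurface in a space of dimension $m$. Its tangent space is $W=E^\perp\cap T_xM$, and its second fundamental form is $h|_W/|\nu^\perp|$. Its Gauss map sends the set $\{h|_W\ge0\}$ onto $\mathbb S^{m-1}$. On that set,
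\[
\det h|_W\le\kappa_1\cdots\kappa_{m-1}\le\sigma_{m-1}.
\]
The first inequality is eigenvalue interlacing. The second follows by induction from $\sigma_{m-1}(\kappa)\ge\kappa_1\sigma_{m-2}(\kappa|1)$, which holds on $\bar\Gamma_m$. The coarea formula now gives
\[
|\mathbb S^{m-1}|\,|PM|\le\int_{\{\nu^\perp\ne0\}}\sigma_{m-1}\,|\nu^\perp|^{2-m}\,d\mu .
\]
The average of $|\nu^\perp|^{2-m}$ over $E$ is a finite constant, since $|y|^{2-m}$ is locally integrable on $\R^m$. Averaging (\ref{proj}) and using Jensen's inequality, we conclude that
\[
\int_M\sigma_{m-1}\,d\mu\le C\Big(\int_M\sigma_{m-1}\,d\mu\Big)^{\frac1p}\int_M\sigma_m\,d\mu .
\]
This is (\ref{AFI}) up to a constant. \qed

\medskip

These results do not settle (\ref{AFI}) with its sharp constant for all $k$-convex domains. For $m\ge2$, Theorem \ref{tA} compares $V_{n-m}$ with the area and not with $V_{n+1-m}$. For $m=1$ and $n\ge3$, the case of a general mean convex domain, raised again in \cite{FM}, remains open. In Theorem \ref{tA}, the additional order of convexity is used, through Lemma \ref{lAlg}(ii), to control the restrictions of $h$ to hyperplanes. Theorem \ref{tB} shows that for $m=1$ it can be replaced by a pinching condition which becomes weaker as the dimension grows.

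\end{document}
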